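\documentclass[10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}
\newcommand{\err}{\mathrm{err}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\R}{\mathbb{R}}

\title{\textbf{The limiting test error of boosted decision stumps}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When boosting is run to convergence it fits every training label, including the noisy ones. How well the resulting classifier predicts is one of the oldest questions about the method. Exact answers exist for linear base learners, but have been missing for decision stumps, whose thresholds are chosen from the data. We give an exact answer for stumps with $n$ samples and $p$ features when $p\to\infty$ and $p/n\to0$, at arbitrary rates. Every ensemble of nearly maximal margin has the test error of a deterministic additive score corrupted by independent Gaussian noise. The score and the noise level solve an explicit variational problem. We also determine the maximum margin, which is of order $\sqrt p/n$, with its exact constant. As a consequence, AdaBoost with stumps, run to convergence, is inconsistent in every sufficiently large fixed dimension, for all noisy distributions with density bounded above and below whose Bayes error is bounded away from $1/2$. The overfitting is mild when the noise is small: if the labels of a one-feature rule are flipped with probability $\varepsilon$, the limiting excess error is $\varepsilon^{9/4+o(1)}$, against about $\varepsilon$ for the nearest neighbor rule. The proof rests on a Gaussian universality theorem in which each feature contributes an infinite-dimensional block to the design.
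\end{abstract}

\section{Introduction}

AdaBoost \cite{FS97} builds a weighted vote of simple classifiers. Its test error often remains small long after its training error has reached zero. Schapire, Freund, Bartlett and Lee \cite{SFBL98} explained this through margins and asked for a more precise theory. Breiman \cite{Bre99,Bre04} questioned the explanation and raised the problem of consistency. It is now known that early stopping makes boosting consistent \cite{Jia04,ZY05,BT07}, and that boosting with small steps and no stopping approaches the maximum $\ell_1$ margin \cite{RZH04,ZY05,Tel13}.

Much less is known about the test error at the end of this path. Liang and Sur \cite{LiS22} computed it when the base learners are the coordinates of a Gaussian vector whose dimension is proportional to the sample size. In practice the base learners are trees, and the simplest trees are the stumps $\pm\sign(x_j-t)$. A single feature then supplies a continuum of strongly dependent binary learners, and the data are separable however small $p/n$ may be. Experiments show that boosted stumps overfit noisy labels \cite{MW08,WOBM17}. To our knowledge, no formula for the amount of overfitting has been proved, or proposed, in dimension greater than one.

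To describe our answer, let $(x_i,y_i)_{i=1}^n$ be i.i.d.\ copies of $(X,Y)\in[0,1)^p\times\{\pm1\}$. An \emph{ensemble} is a convex combination $f$ of stumps. Its margin is $\min_iy_if(x_i)$ and its test error is $\err(f)=P(Yf(X)\le0)$. Let $\rho_n$ be the largest margin of an ensemble. For an additive function $m(x)=\sum_jm_j(x_j)$ and $r\ge0$, put
\begin{equation}\label{eq:ell}
\ell(m,r)=E\big(1-Ym(X)-rZ\big)_+^2,\qquad J_*=\min_{m,\;r>0}\frac{\ell(m,r)}{r},
\end{equation}
where $Z\sim N(0,1)$ is independent of $(X,Y)$. Let $(m_*,r_*)$ be the minimizer. We prove the following.

\medskip
\emph{Suppose that $(X,Y)$ has a density that is bounded above and below and is not too rough. If $p\to\infty$ and $p/n\to0$, then every ensemble $\hat f$ with margin $(1-o(1))\rho_n$ satisfies}
\[
\err(\hat f)\approx P\big(Y(m_*(X)+r_*Z)\le0\big),\qquad\text{and}\qquad \rho_n\approx\frac{4\pi}{\sqrt6\,J_*}\,\frac{\sqrt p}{n}.
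\]

Like the Cover--Hart formula for the nearest neighbor rule \cite{CH67}, this expression for the error involves only the law of $(X,Y)$. The ratio $p/n$ does not appear. Since $p$ may grow arbitrarily slowly, the result also describes every large fixed dimension, up to an error that vanishes as that dimension grows. We do not treat deeper trees or small $p$.

\subsection{Outline of the results}
Section \ref{sec:ex} lists models to which the theory applies. Section \ref{sec:pre} gives the assumptions and describes the variational problem. Section \ref{sec:main} states the results, and Section \ref{sec:ill} evaluates the formula for label flips. Earlier work is discussed in Section \ref{sec:lit}. The main proofs are in Section \ref{sec:proofs}, and Section \ref{sec:disc} lists what remains open. Auxiliary lemmas are proved in the Appendix.

\subsection{Notations}
Let $P_0$ be the uniform law on $[0,1)^p\times\{\pm1\}$, with expectation $E_0$. We write $\|\cdot\|$ for the $L^2(P_0)$ norm, $|\cdot|$ for the Euclidean norm, and $\Phi,\varphi$ for the standard normal distribution function and density. The additive functions in $L^2(P_0)$ form a closed subspace $\cA$.

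The class $\cH$ of stumps consists of the functions $\pm\sign(x_j-t)$, $t\in\R$, with $\sign(0)=1$. It contains the constants $\pm1$. For $f$ in its linear span, $\|f\|_\cH$ is the infimum of $\sum_k|a_k|$ over all representations $f=\sum_ka_kh_k$ with $h_k\in\cH$. Such an $f$ is an additive step function. With $\TV(f)=\sum_j\TV(f_j)$ denoting total variation, we have $\TV(f)\le2\|f\|_\cH$ and $\|f\|_\infty\le\|f\|_\cH$.

A \emph{partition} $\cP=(\cP_1,\dots,\cP_p)$ divides each coordinate axis into finitely many half-open intervals, and $|\cP|$ is the total number of intervals. Its \emph{cells} are the products of intervals. The \emph{$k$-grid} divides every axis into $k$ equal intervals. An additive step function $g=\sum_jg_j$ is \emph{$\cP$-centered} if $\int_Ig_j=0$ for all $j$ and all $I\in\cP_j$. We then write $\TV_\cP(g)=\sum_j\sum_{I\in\cP_j}\TV(g_j|_I)$, which ignores jumps at the endpoints of the intervals.

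Constants $c,C$ may change from line to line. They never depend on $n$, $p$ or the density, except through the bound $\kappa$ below. We fix
\[
c_0=\pi^2/48,\qquad b=4\sqrt{2c_0}=2\pi/\sqrt6 .
\]

\section{Examples of noisy classification problems}\label{sec:ex}
The three models below satisfy our assumptions whenever $p\to\infty$ and $p/n\to0$. Stump ensembles are invariant under increasing transformations of the features, so the unit cube is only a normalization. For instance, uniform features may be replaced by Gaussian ones.

\subsection{Label flips}\label{sec:flip}
Let $X$ be uniform and let $\sigma:[0,1)\to\{\pm1\}$ be a fixed measurable function. Let $Y=\sigma(X_1)$ with probability $1-\varepsilon$ and $Y=-\sigma(X_1)$ otherwise, where $0<\varepsilon<1/2$. A constant $\sigma$ gives the pure noise model used in \cite{WOBM17}.

\subsection{A few informative features}
Let $(X_1,\dots,X_k,Y)$ have any fixed density bounded above and below, and let the other features be independent and uniform. The informative features may be dependent, and the Bayes rule need not be additive. Simulations of this type appear in \cite{MW08}.

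\subsection{Many weak features}
Let $X$ be uniform and $P(Y=1\mid X)=F(p^{-1/2}\sum_ju_j(X_j))$. Here $F$ is Lipschitz with values in a compact subset of $(0,1)$, and the $u_j$ have uniformly bounded variation. Averaging each $u_j$ over $M$ equal intervals changes the argument of $F$ by $O(M^{-1/2})$ in $L^2$, which verifies Assumption \ref{a3} below.

\section{Preliminaries}\label{sec:pre}
\subsection{Assumptions}
Limits are taken along an arbitrary sequence of triples $(n,p,P)$, where $P$ is the law of $(X,Y)$. In particular, $J_*,m_*,r_*$ may vary along the sequence.

\begin{assumption}\label{a1}
$P$ has a density $q$ with respect to $P_0$, and $\kappa\le q\le1/\kappa$ for a fixed $\kappa\in(0,1]$.
\end{assumption}
\begin{assumption}\label{a2}
$p\to\infty$ and $p/n\to0$.
\end{assumption}
\begin{assumption}\label{a3}
There are integers $M=o(n/p)$ such that $E_0|q-q^\circ|\to0$, where $q^\circ(\cdot,y)$ is obtained by averaging $q(\cdot,y)$ over each cell of the $M$-grid.
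\end{assumption}

Assumption \ref{a1} says that both labels can occur everywhere, and it limits the dependence among the features. Assumption \ref{a3} says that the distribution can be resolved with $o(n)$ splits. It places no restriction on the corollary for fixed dimension.

\subsection{Margins and AdaBoost}
By rescaling,
\begin{equation}\label{eq:rho}
1/\rho_n=\inf\{\|f\|_\cH:\ y_if(x_i)\ge1\text{ for all }i\}.
\end{equation}
We call $f$ \emph{feasible} if it satisfies the constraints in \eqref{eq:rho}. AdaBoost with shrinkage $\nu\in(0,1]$ starts from $F_0=0$. In round $t$ it forms probability weights $D_t(i)\propto e^{-y_iF_{t-1}(x_i)}$, selects a stump $h_t$ maximizing $\gamma_t=\sum_iD_t(i)y_ih_t(x_i)$, and sets $F_t=F_{t-1}+\alpha_th_t$ with $\alpha_t=\nu\tanh^{-1}\gamma_t$. The original algorithm has $\nu=1$.

\subsection{The variational problem for the test error}
\begin{lemma}\label{lem:pop}
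Under Assumption \ref{a1}, the minimum in \eqref{eq:ell} is attained at a unique $(m_*,r_*)\in\cA\times(0,\infty)$, and $\kappa/2\le J_*\le2$. For all $m\in\cA$ and $r\ge0$,
\begin{align}
\ell(m,r)&\ge\tfrac{\kappa}{4}\big(1+\|m\|^2+r^2\big),\label{eq:coerc}\\
\ell(m,r)-J_*r&\ge\tfrac{\kappa}{20}\big(\|m-m_*\|^2+(r-r_*)^2\big).\label{eq:gap}
\end{align}
\end{lemma}

We define
\[
\err(m,r)=E\,\Phi\big(-Ym(X)/r\big),\qquad \err_*=\err(m_*,r_*),
\]
and we write $\err_B$ for the Bayes error.

\section{Main results}\label{sec:main}

\begin{theorem}\label{thm:margin}
Under Assumptions \ref{a1}--\ref{a3},
\[
\frac{nJ_*}{\sqrt p}\,\rho_n\ \xrightarrow{P}\ \frac{4\pi}{\sqrt6}.
\]
\end{theorem}

The maximum margin ensemble need not be unique, and algorithms only approximate it. The next result is therefore uniform over all nearly optimal ensembles.

\begin{theorem}\label{thm:err}
Suppose that Assumptions \ref{a1}--\ref{a3} hold.
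\begin{enumerate}
\item[(i)] For every deterministic sequence $\delta_n\in[0,2/3]$,
\[
\sup\big\{|\err(f)-\err_*|:\ f\text{ an ensemble with margin at least }(1-\delta_n)\rho_n\big\}\le C(\kappa)\sqrt{\delta_n}+o_P(1).
\]
\item[(ii)] If $\err_B\le\frac12-a$ for a fixed $a>0$, then there is $c(\kappa,a)>0$ such that, with probability tending to one, every ensemble with margin at least $\rho_n/3$ has $\err(f)\ge\err_B+c(\kappa,a)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:ada}
Suppose that Assumptions \ref{a1}--\ref{a3} hold, that $\nu_n\in(0,1]$, and that $\nu_nt_np/(n^2\log n)\to\infty$. Then AdaBoost with shrinkage $\nu_n$ satisfies
\[
\sup_{t\ge t_n}|\err(F_t)-\err_*|\le C(\kappa)\sqrt{\nu_n}+o_P(1).
\]
If $\err_B\le\frac12-a$, then also $\inf_{t\ge t_n}\err(F_t)\ge\err_B+c(\kappa,a)$ with probability tending to one.
\end{corollary}

We now return to the classical setting, in which the distribution is fixed and only $n$ grows.

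\begin{corollary}\label{cor:fixed}
Given $\kappa,a,\delta>0$, there is $p_0$ with the following property. Fix $p\ge p_0$ and any $P$ satisfying Assumption \ref{a1}. For all large $n$, with probability at least $1-\delta$,
\begin{enumerate}
\item[(i)] every maximum margin ensemble has $|\err(f)-\err_*|\le\delta$;
\item[(ii)] if $\err_B\le\frac12-a$, every ensemble with margin at least $\rho_n/3$ has $\err(f)\ge\err_B+c(\kappa,a)$.
\end{enumerate}
In particular, in case (ii), AdaBoost with any fixed $\nu\in(0,1]$ and $t_n\gg n^2\log n$ rounds is inconsistent.
\end{corollary}

For label flips the variational problem reduces to two scalar equations. Put $H(u)=u\Phi(u)+\varphi(u)$.

\begin{corollary}\label{cor:flip}
In the model of Section \ref{sec:flip}, under Assumption \ref{a2}, the test error of every ensemble with margin $(1-o(1))\rho_n$ converges in probability to
\[
\mathcal R(\varepsilon)=\varepsilon+(1-2\varepsilon)\,\Phi\Big(-\frac{s+t}{2}\Big),
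\]
where $s<t$ is the unique solution of
\begin{equation}\label{eq:st}
(1-\varepsilon)H(-s)=\varepsilon H(t),\qquad t-s=\frac{\Phi(-s)}{H(-s)}+\frac{\Phi(t)}{H(t)} .
\end{equation}
As $\varepsilon\to0$, we have $\mathcal R(\varepsilon)-\varepsilon=\varepsilon^{9/4+o(1)}$.
\end{corollary}

\section{Illustration}\label{sec:ill}
The table gives approximate values of $\mathcal R(\varepsilon)$, obtained by solving \eqref{eq:st} numerically, next to the Cover--Hart limit for the nearest neighbor rule. These are values of limiting formulas, not simulation results.
\begin{center}
\begin{tabular}{lccccc}
\hline
Bayes error $\varepsilon$&0.01&0.05&0.10&0.20&0.30\\
Boosted stumps, $\mathcal R(\varepsilon)$&0.015&0.089&0.178&0.323&0.423\\
Nearest neighbor, $2\varepsilon(1-\varepsilon)$&0.020&0.095&0.180&0.320&0.420\\
\hline
\end{tabular}
\end{center}
Under heavy noise the two methods overfit by almost the same amount. They separate as the noise decreases. The ratio of the error to the Bayes error tends to $2$ for the nearest neighbor rule, and to $1$ for boosted stumps. This agrees with the common experience that boosting overfits visibly on noisy data and very little on clean data.

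\section{Related Literature}\label{sec:lit}
The closest result is that of Liang and Sur \cite{LiS22}, who found the margin and the test error of boosting with Gaussian linear learners when $p/n$ has a positive limit. They also proved universality of the margin for random features. A Gaussian squared hinge functional like $\ell$ appears there and in the earlier analysis of the $\ell_2$ margin \cite{MRSY19}. Rates for overparametrized linear learners are given in \cite{CKLG22}, and the recent paper \cite{SLL26} studies $\ell_2$-boosting with a fixed dictionary, treating adaptive trees by experiment. Jiang \cite{Jia02} gave special examples, such as a single predictor, in which unstopped boosting is inconsistent. In the terminology of \cite{Mal22}, Corollary \ref{cor:flip} says that boosted stumps show tempered overfitting, and it gives the whole noise profile.

Our proof follows a scheme that is well established for regression. One proves universality of optimal values over sets of delocalized parameters, by the Lindeberg method \cite{Cha06,KM11} or by interpolation \cite{MS22}. One then locates the optimizer through a gap in the Gaussian problem \cite{MM21,HS23}. Lahiry and Sur \cite{LaS24} used this scheme for additive models with a given finite basis, treating each feature as a block of the design and applying Stein's method across blocks. We use the same blockwise normal approximation. Conditioning on a non-Gaussian part of small complexity has been used in other problems, for example in \cite{MiW26}.

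In our setting the blocks are infinite-dimensional, the problem is a linear program with hard constraints, and we need to control all approximate optimizers. We therefore do not prove delocalization by leaving out variables. Instead we delocalize an arbitrary ensemble by conditioning on a partition adapted to its variation. The exact constant comes from the duality between total variation penalties and taut strings \cite{MvdG97,DK01}, and from the energy of the Brownian taut string \cite{LS15,LP24}. Lemma \ref{lem:interp} is a quotient property in the sense of \cite{Woj10}, and its proof uses random rounding as in \cite{KL20}.

\section{Proofs}\label{sec:proofs}
Assumptions \ref{a1}--\ref{a3} are in force until the proofs of the corollaries. The argument explains why $\ell(m,r)$ is divided by $r$.

Let $f$ be feasible, with $\TV(f)=vn/\sqrt p$. We split it as $m+g$, where $m$ is constant on the cells of a partition with $o(n)$ intervals and every component of $g$ is uniformly small. The part $m$ is too simple to fit the noise. The part $g$ behaves like a Gaussian linear predictor of norm $r=\|g\|$. In the Gaussian model, the constraints can be met when $n\,\ell(m,r)$ is below the squared Gaussian width of the set of possible $g$. A Brownian calculation shows that this squared width is $nbvr$. Hence the least possible $v$ is $\min\ell(m,r)/(br)$.

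\subsection{The Gaussian model}
We use Gordon's comparison inequality \cite{Gor85} and its convex converse \cite[Theorem 3]{TOH15}; see also \cite{MM21}.

\begin{lemma}\label{lem:gordon}
Let $G_1,\dots,G_n,W$ be independent isonormal Gaussian processes on a finite-dimensional Hilbert space, and let $\mathbf Z\sim N(0,I_n)$ be independent of them. Let $S$ be a compact metric space, $s\mapsto g_s$ a continuous map into the Hilbert space, $U\subset\R^n$ compact, and $Q$ continuous on $S\times U$. Put
\[
\Lambda=\min_s\max_u\Big\{\sum_iu_iG_i(g_s)+Q(s,u)\Big\},\qquad
\Lambda'=\min_s\max_u\big\{\|g_s\|\langle u,\mathbf Z\rangle+|u|W(g_s)+Q(s,u)\big\}.
\]
Then $P(\Lambda\le t)\le2P(\Lambda'\le t)$ for every $t$. If $g_s=s$, the sets $S,U$ are convex and $Q$ is convex-concave, then also $P(\Lambda\ge t)\le2P(\Lambda'\ge t)$.
\end{lemma}

By symmetry, the signs of $G_i$, $W$ and $\mathbf Z$ may be changed freely. For centered additive functions we realize $W$ as $W(g)=\sum_j\int g_j\,dW_j$, with independent Brownian motions $W_j$.

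For one Brownian motion $B$ and a step function $h$ on $[0,T)$, let
\[
Q_T(h)=\int_0^Th\,dB-\frac12\int_0^Th^2-\TV(h),\qquad e(T)=E\sup_hQ_T(h).
\]
Let $\TV^\circ(h)$ be the total variation of $h$ extended by zero to the real line.

\begin{lemma}\label{lem:bm}
Let $0<\delta<c_0$.
\begin{enumerate}
\item[(i)] There is $C_\delta$ such that $e(T)\le(c_0+\delta)T+C_\delta$ for all $T>0$.
\item[(ii)] There are $T$ and a random step function $h$ on $[0,T)$, which is a function of $B$ with finite range, such that $\int_0^Th=0$ and
\[
E\Big[\int_0^Th\,dB-\frac12\int_0^Th^2-\TV^\circ(h)\Big]\ge(c_0-\delta)T .
\]
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:width}
Let $\delta>0$, let $v_n\ge0$ be bounded, and let $\cP$ be deterministic with $|\cP|=o(n)$. With probability tending to one, every $\cP$-centered $g$ with $\TV_\cP(g)\le v_nn/\sqrt p$ satisfies
\[
W(g)_+^2\le n\big(bv_n\|g\|+\delta(1+\|g\|)^2\big).
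\]
\end{lemma}

\subsection{Universality of the optimum}
Let $\cP$ be a deterministic partition refining the $M$-grid, and let $\Theta$ be a finite deterministic family of pairs $(m_\theta,g_\theta)$. Suppose that $m_\theta$ is constant on cells, that $g_\theta$ is $\cP$-centered, and that
\begin{equation}\label{eq:deloc}
\max_j\|g_{\theta,j}\|_\infty\le p^{-9/20}.
\end{equation}
Let $G_i$ be independent isonormal processes on $L^2(P_0)$, independent of the data. For a loss $\psi$, define
\[
L(\theta)=\frac1n\sum_i\psi\big(y_i[m_\theta(x_i)+g_\theta(x_i)]\big),\qquad
L^G(\theta)=\frac1n\sum_i\psi\big(y_i[m_\theta(x_i)+G_i(g_\theta)]\big).
\]

\begin{proposition}\label{prop:univ}
We have $E\min_\Theta L-E\min_\Theta L^G\to0$ in each of the following cases.
\begin{enumerate}
\item[(a)] $\psi$ is a fixed bounded function with three bounded continuous derivatives, and $\log|\Theta|=o(np^{1/20})$.
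\item[(b)] $\psi(t)=(1-t)_+^2$, $\log|\Theta|=O(n)$, and $E_0m_\theta^4+\sum_j\|g_{\theta,j}\|_\infty^2$ is bounded uniformly in $\theta$ and $n$.
\end{enumerate}
\end{proposition}

The proposition holds along every admissible sequence $(\cP,\Theta)$. The convergence is therefore uniform over all choices with a common bound on $|\Theta|$.

\begin{proof}
\textbf{Step 1: Reduction to one sample.} For $\beta\ge1$, the soft minimum $-(\beta n)^{-1}\log\sum_\theta e^{-\beta nL(\theta)}$ is within $\log|\Theta|/(\beta n)$ of the minimum. Replace the $n$ summands of $L$ by those of $L^G$, one at a time, conditioning on the others. The total change in the expected soft minimum is at most
\begin{equation}\label{eq:one}
\sup_w|EF(\xi)-EF(\zeta)|,\qquad F(z)=-\frac1\beta\log\sum_\theta w_\theta\,e^{-\beta\psi(Y[m_\theta(X)+z_\theta])}.
\end{equation}
Here $w$ ranges over deterministic probability vectors, $\xi_\theta=g_\theta(X)$ and $\zeta_\theta=G(g_\theta)$, with $G$ an independent copy of $G_1$.

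\textbf{Step 2: Bounded losses.} Let $\psi$ be as in (a) and let $1\le\beta\le p^{1/20}$. We show that \eqref{eq:one} is at most $C_\psi(p^{-1/5}+E_0|q-q^\circ|)$. Taking $\beta=p^{1/20}$ then proves (a).

Since $|F|\le\|\psi\|_\infty$, we may replace $q$ by $q^\circ$ at a cost of $C_\psi E_0|q-q^\circ|$. Then, given $Y$ and the cell containing $X$, the point $X$ is uniform on that cell, and the function $F$ is determined. Let $X'$ be a conditionally independent copy of $X$. Write $\xi^j_\theta=g_{\theta,j}(X_j)$ and $\tilde\xi^j_\theta=g_{\theta,j}(X'_j)$. Differentiation gives
\begin{equation}\label{eq:der}
|\partial_\theta\partial_{\theta'}F|\le C_\psi\beta\big(\pi_\theta\pi_{\theta'}+\pi_\theta1_{\theta=\theta'}\big),\qquad
\sum_{\theta,\theta',\theta''}|\partial_\theta\partial_{\theta'}\partial_{\theta''}F|\le C_\psi\beta^2,
\end{equation}
where the Gibbs probability vector $\pi=\pi(z)$ satisfies $\pi_\theta\le e^{C_\psi\beta}w_\theta$.

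Put $U=\sqrt t\,\xi+\sqrt{1-t}\,\zeta$ and $U^j=U-\sqrt t(\xi^j-\tilde\xi^j)$. Given the cell and $Y$, the vector $\xi^j$ is centered and independent of $U^j$. Hence $E[\partial_\theta F(U^j)\xi^j_\theta]=0$. Subtract this identity from $E[\partial_\theta F(U)\xi^j_\theta]$ and expand around $U$, using \eqref{eq:deloc} and \eqref{eq:der}. Integrate the Gaussian term by parts. This gives
\[
\frac{d}{dt}EF(U)=\frac12\sum_{\theta,\theta'}E\big[\partial_\theta\partial_{\theta'}F(U)\,\Gamma_{\theta\theta'}\big]+O\big(\beta^2p\cdot p^{-27/20}\big),
\]
where
\[
\Gamma_{\theta\theta'}=\sum_j\xi^j_\theta\big(\xi^j_{\theta'}-\tilde\xi^j_{\theta'}\big)-E_0[g_\theta g_{\theta'}].
\]
The remainder is $O(p^{-1/4})$.

If $(X,Y)$ has law $P_0$, the summands in $\Gamma_{\theta\theta'}$ are independent and bounded by $2p^{-9/10}$, and $\Gamma_{\theta\theta'}$ has mean zero. Hoeffding's inequality and $q^\circ\le1/\kappa$ give
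\[
P\big(|\Gamma_{\theta\theta'}|>p^{-1/4}\big)\le2\kappa^{-1}e^{-p^{3/10}/8}.
\]
Also $|\Gamma_{\theta\theta'}|\le3p^{1/10}$. Use the weights $\pi$ in \eqref{eq:der} where $|\Gamma_{\theta\theta'}|\le p^{-1/4}$, and the deterministic bound $e^{C_\psi\beta}w$ elsewhere. The main term is then at most
\[
C_\psi\beta\big(p^{-1/4}+e^{2C_\psi\beta}p^{1/10}e^{-p^{3/10}/8}\big)=O(p^{-1/5}).
\]
Integrating over $t\in[0,1]$ proves the claim.

\textbf{Step 3: The squared hinge loss.} Fix $\beta\ge1$. In either model, let $\psi_\theta$ be the loss of $\theta$ in \eqref{eq:one}. The assumptions in (b) give $E\psi_\theta^2\le C$. Let $F_R$ be defined with $\min(\psi,R^2)$ in place of $\psi$, and put $\omega=\sum_\theta w_\theta1\{\psi_\theta>R^2\}$. Then $E\omega\le C/R^4$.

The sum in \eqref{eq:one} is at least $(1-\omega)e^{-\beta R^2}$, and truncation increases it by at most $\omega e^{-\beta R^2}$. Thus $0\le F-F_R\le2\omega$ when $\omega\le1/2$. In all cases $F-F_R\le\sum_\theta w_\theta\psi_\theta$, by Jensen's inequality. The Cauchy--Schwarz inequality gives $E(F-F_R)\le C/R^2$.

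The function $\min(\psi,R^2)$ is a uniform limit of functions covered by Step 2, and $F$ is $1$-Lipschitz in $\psi$ for the supremum norm. So \eqref{eq:one} tends to zero for each fixed $\beta$. Letting $\beta\to\infty$ proves (b).
\end{proof}

\subsection{A constraint on all feasible ensembles}
We first work with the truncated loss
\[
\ell_R(m,r)=E\min\big\{(1-Ym(X)-rZ)_+^2,\ R^2(1+r)^2\big\}.
\]
The next lemma removes the truncation without losing additivity.

\begin{lemma}\label{lem:trunc}
For every $K>0$ there is $C=C(K,\kappa)$ with the following property. Let $R\ge C$, $m\in\cA$ and $r\ge0$, and suppose that $\ell_R(m,r)\le Kr+\frac{\kappa}{28}(1+r)^2$. Then $r\le C$, and there is $m'\in\cA$ with
\[
P\big(m'(X)\ne m(X)\big)\le C/R,\qquad \ell(m',r)\le\ell_R(m,r)+C/R,\qquad E_0m'^4\le CR .
\]
\end{lemma}

\begin{proposition}\label{prop:lower}
Let $v_n\ge0$ be a bounded deterministic sequence and let $\delta>0$. With probability tending to one, for every feasible $f$ with $\|f\|_\cH\le v_nn/(2\sqrt p)$ there are $m\in\cA$ and $r>0$ such that
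\[
\ell(m,r)\le bv_nr+\delta,\qquad|\err(f)-\err(m,r)|\le\delta .
\]
\end{proposition}

\begin{proof}
Fix $\bar v\ge1$ with $v_n\le\bar v$. Constants in this proof may depend on $\bar v$.

\textbf{Step 1: Discretization.} Put
\[
d(f,f')=\frac1n\sum_i\min\{|f-f'|(x_i),1\}+E\min\{|f-f'|(X),1\}.
\]
Choose a multiple $N$ of $M$ with $np^2\le N\le2np^2$. Let $\bar f_j$ be the average of $f_j$ over the intervals of the $N$-grid, with the constant term of $f$ included in $f_1$. Then $\TV(\bar f)\le\TV(f)\le v_nn/\sqrt p$.

The expected fraction of samples that share a grid interval with another sample, in at least one coordinate, is at most $Cnp/N\le C/p$. The sum of $|f-\bar f|(x_i)$ over the remaining samples is at most $\TV(f)$. Also $E|f-\bar f|(X)\le\TV(f)/(\kappa N)$. Hence $d(f,\bar f)=o_P(1)$, uniformly in $f$.

Next put $\Delta=p^{-1/2-1/40}$ and $\tilde f_j=\Delta\lfloor\bar f_j/\Delta+U_j\rfloor$, with independent uniform $U_j\in[0,1]$. This rounding is monotone and unbiased, and its errors are independent across $j$. Therefore
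\[
E_U\TV(\tilde f)=\TV(\bar f),\qquad E_Ud(\bar f,\tilde f)\le\sqrt p\,\Delta=p^{-1/40}.
\]
Put $v_n'=(1+p^{-1/80})v_n$. By Markov's inequality, $\TV(\tilde f)\le v_n'n/\sqrt p$ with probability at least $p^{-1/80}/2$, while $d(\bar f,\tilde f)>4p^{-1/80}$ with probability at most $p^{-1/80}/4$. So some realization satisfies the first bound and has $d(\bar f,\tilde f)\le4p^{-1/80}$.

This $\tilde f$ belongs to the deterministic set $\cF$ of additive functions that are constant on the cells of the $N$-grid, take values in $\Delta\mathbb Z\cap[-Cn,Cn]$, and have variation at most $v_n'n/\sqrt p$. An element of $\cF$ is determined by its value at the origin and by a multiset of at most $k=\lceil2\bar vnp^{1/40}\rceil$ jumps of size $\Delta$. Each jump has at most $2pN$ possible signed locations. Thus
\[
\log|\cF|\le C\log n+\log\binom{2pN+k}{k}\le Cnp^{1/40}\log p=o(np^{1/20}).
\]

\textbf{Step 2: Delocalization.} Given $\tilde f\in\cF$, scan each axis from left to right. Make a cut whenever the variation accumulated since the previous cut, including the current jump, exceeds $p^{-9/20}$. This makes at most $k'=\lceil2\bar vnp^{-1/20}\rceil$ cuts in total. Add the points of the $M$-grid.

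The resulting partition belongs to the deterministic family $\mathfrak P$ obtained by adding at most $k'$ points of the $N$-grid to the $M$-grid. We have
\[
\log|\mathfrak P|\le k'\log(epN/k')=o(n),\qquad\max_{\cP\in\mathfrak P}|\cP|\le pM+k'=o(n).
\]
For $\cP\in\mathfrak P$, let $\cF_\cP$ consist of the $\tilde f\in\cF$ whose components oscillate by at most $p^{-9/20}$ on each interval of $\cP$. These sets cover $\cF$.

For $\tilde f\in\cF_\cP$, let $m$ be its $P_0$-average over cells, and put $g=\tilde f-m$ and $r=\|g\|$. Then $m\in\cA$, the function $g$ is $\cP$-centered and satisfies \eqref{eq:deloc}, and $\TV_\cP(g)\le v_n'n/\sqrt p$.

Fix $R\ge1$ and $0<\delta_1\le\kappa/28$. Call $\tilde f\in\cF_\cP$ \emph{bad} if
\[
\ell_R(m,r)>bv_nr+\delta_1(1+r)^2 ,
\]
and let $\Theta_\cP$ be the deterministic set of bad elements. We may ignore partitions for which it is empty.

\textbf{Step 3: The gap in the Gaussian model.} Let $\gamma=\delta_1/(9R^2)$. Choose a smooth $\psi:\R\to[0,1]$ equal to $1$ on $(-\infty,1-\gamma]$ and to $0$ on $[1,\infty)$. Let $\cZ$ be the closed set of vectors in $\R^n$ with at most $\gamma n$ coordinates below $1-\gamma$. If $L^G(\tilde f)\le\gamma$, then $(y_i[m(x_i)+G_i(g)])_i\in\cZ$.

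Condition on the data and apply Lemma \ref{lem:gordon} with $t=0$. Take $s=(\tilde f,z)\in\Theta_\cP\times\cZ$, let $U$ be the unit ball, and put $Q=\sum_iu_i(y_im(x_i)-z_i)$. To ensure compactness, first restrict $z$ to a ball and then let its radius grow. We obtain
\begin{equation}\label{eq:escape}
P\big(\min_{\Theta_\cP}L^G\le\gamma\big)\le2P\Big(\exists\tilde f\in\Theta_\cP:\ \mathrm{dist}\big((y_im(x_i)+rZ_i)_i,\cZ\big)\le W(g)\Big).
\end{equation}
Truncate each squared violation at $R^2(1+r)^2$. Discarding $\gamma n$ coordinates lowers the average by at most $\gamma R^2(1+r)^2$. Moving the threshold from $1$ to $1-\gamma$ lowers it by at most $2\gamma R(1+r)$. Hence the squared distance in \eqref{eq:escape}, divided by $n$, is at least
\[
\frac1n\sum_i\min\big\{(1-y_im(x_i)-rZ_i)_+^2,\ R^2(1+r)^2\big\}-\frac{\delta_1}{3}(1+r)^2 .
\]
After division by $(1+r)^2$, the summands take values in $[0,R^2]$. Their level sets are halfspaces in the $|\cP|+1$ variables $Z$ and $Y1_I(X_j)$. By the Vapnik--Chervonenkis inequality, the average is $\ell_R(m,r)+(1+r)^2O_P(R^2\sqrt{|\cP|/n})$, uniformly in $(m,r)$.

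With probability tending to one, the squared distance therefore exceeds $n(bv_nr+\frac{\delta_1}3(1+r)^2)$ for every bad $\tilde f$. By Lemma \ref{lem:width}, applied with $v_n'=v_n+o(1)$, this is at least $W(g)_+^2$. So \eqref{eq:escape} tends to zero. The argument applies to any sequence of partitions in $\mathfrak P$, so the convergence is uniform over $\mathfrak P$.

\textbf{Step 4: Return to stumps.} For large $n$, Step 3 gives $E\min_{\Theta_\cP}L^G\ge\gamma/2$ for all $\cP\in\mathfrak P$. Proposition \ref{prop:univ}(a) then gives $E\min_{\Theta_\cP}L\ge\gamma/3$. By the bounded differences inequality,
\[
P\big(\min_{\Theta_\cP}L\le\gamma/4\big)\le e^{-\gamma^2n/72}.
\]
Since $|\mathfrak P|=e^{o(n)}$, with probability tending to one every bad function, for every partition, has $L>\gamma/4$.

A feasible $f$ has zero empirical $\psi$-loss. Its approximation therefore has $L(\tilde f)\le C_\psi d(f,\tilde f)=o_P(1)$ uniformly in $f$, and is not bad. Lemma \ref{lem:trunc}, with $K=b\bar v$, now gives $r\le C$ and $m'\in\cA$ with
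\[
P(m'\neq m)\le C/R,\qquad\ell(m',r)\le bv_nr+C\delta_1+C/R .
\]
Here $C$ does not depend on $R$ or $\delta_1$. Choose $R$ large and $\delta_1$ small. The first assertion follows for $(m',r)$, and \eqref{eq:coerc} gives $r\ge r_0:=\kappa/(8b\bar v)$.

Finally, let $\phi:\R\to[0,1]$ be smooth and constant outside a compact set. Proposition \ref{prop:univ}(a) with $|\Theta|=1$, together with the bound on $d(f,\tilde f)$, gives
\[
\big|E\phi(Yf(X))-E\phi(Ym'(X)+rZ)\big|\le C/R+o_P(1)
\]
uniformly in $f$. The expectations here are over the test point only. The variable $Ym'(X)+rZ$ has density at most $1/r_0$. Sandwiching $1_{(-\infty,0]}$ between two such functions $\phi$, which differ only on an interval of length $\delta r_0/2$, proves the second assertion.
\end{proof}

\subsection{Construction of an ensemble with large margin}
Universality produces an ensemble that satisfies the constraints approximately. The next lemma corrects the violations at negligible cost.

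\begin{lemma}\label{lem:interp}
Suppose only that Assumption \ref{a1} holds and $p\le n$. With probability at least $1-e^{-n}$, every $z\in\R^n$ has the form $(f(x_i))_{i\le n}$ with $\|f\|_\cH\le C(\kappa)\sqrt{n/p}\,|z|$.
\end{lemma}

\begin{proposition}\label{prop:upper}
$1/\rho_n\le(1+o_P(1))\,J_*n/(2b\sqrt p)$.
\end{proposition}

\begin{proof}
Fix $0<\delta<c_0$ and write $r=r_*$. By Lemma \ref{lem:pop}, $r$ is bounded above and below. Constants in this proof may depend on $\delta$.

\textbf{Step 1: The signal.} Lemma \ref{lem:trunc} gives $m'\in\cA$ with $E_0m'^4\le C$ and $\ell(m',r)\le J_*r+\delta$. Let $m\in\cA$ be the $P_0$-average of $m'$ over the cells of the $M$-grid. Then $E_0m^4\le C$.

For these two functions, replacing $q$ by $q^\circ$ changes $\ell$ by at most $C\|q-q^\circ\|=o(1)$. Under $q^\circ$, averaging decreases $\ell$, by Jensen's inequality. Hence
\[
\bar\ell:=\ell(m,r)\le J_*r+\delta+o(1).
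\]
The indicator of an interval has $\cH$-norm at most $1$. Decomposing $m$ into its mean and centered components therefore gives
\[
\|m\|_\cH\le|E_0m|+M\sum_j\|m_j\|\le CM\sqrt p=o(n/\sqrt p).
\]

\textbf{Step 2: The oscillating part.} Take $T$ and $h$ from Lemma \ref{lem:bm}(ii). Let $Ta_1,Ta_2,Ta_3$ be the expectations of $\int h\,dB$, $\int h^2$ and $\TV^\circ(h)$. Then $a_1\ge a_3+a_2/2+c_0-\delta$, so $a_1,a_2>0$. Two applications of the arithmetic-geometric mean inequality give
\begin{equation}\label{eq:amgm}
a_1^2\ge4a_3\sqrt{2(c_0-\delta)a_2}.
\end{equation}
Put
\[
\mu=\frac{(1+\delta)^2\bar\ell a_2}{r^2a_1^2},\qquad\alpha=\frac{r}{\sqrt{pa_2}},\qquad V=\frac{(1+\delta)^3\bar\ell}{4r\sqrt{2(c_0-\delta)}}\,\frac n{\sqrt p}.
\]
Choose a multiple $N$ of $M$ with $NT=(1+o(1))\mu n/p$, and let $\cP$ be the $N$-grid. Identify each of its $pN$ intervals affinely with $[0,T)$.

Let $\cC$ be the set of additive functions with the following two properties. On each interval, the component is $\alpha$ times an element of the convex hull of $0$ and the range of $h$. The sum of $\TV^\circ$ over all these pieces is at most $V$.

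The set $\cC$ is convex and compact, contains $0$, and has dimension $O(n)$. Its elements are $\cP$-centered, with $\|g_j\|_\infty\le C/\sqrt p$. A compactly supported step function with jumps $d_k$ at $t_k$ equals $\frac12\sum_kd_k\sign(\cdot-t_k)$. Hence $\|g\|_\cH\le V/2$ for all $g\in\cC$.

Define $g_0$ on each interval as $\alpha$ times the function $h$ evaluated at the rescaled increments of $W_j$ on that interval. The $pN$ pieces are i.i.d. By the law of large numbers,
\[
\|g_0\|=r+o_P(1),\qquad W(g_0)=(1+o_P(1))\,\alpha p\sqrt{NT}\,a_1=(1+\delta+o_P(1))\sqrt{n\bar\ell}.
\]
The sum of $\TV^\circ$ over the pieces is $(1+o_P(1))\alpha pNTa_3$. By \eqref{eq:amgm}, this is at most $V$ with probability tending to one, and then $g_0\in\cC$.

\textbf{Step 3: The Gaussian model.} Consider
\[
\Lambda=\min_{g\in\cC}\big|\big((1-y_i[m(x_i)+G_i(g)])_+\big)_i\big|
=\min_{g\in\cC}\ \max_{u\ge0,\,|u|\le1}\sum_iu_i\big(1-y_im(x_i)-y_iG_i(g)\big).
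\]
Conditionally on the data, the convex part of Lemma \ref{lem:gordon} applies. Substituting $g_0$ in the auxiliary problem gives, with probability tending to one,
\[
\Lambda'\le\Big(\big|\big((1-y_im(x_i)-\|g_0\|Z_i)_+\big)_i\big|-W(g_0)\Big)_+ .
\]
Since $E_0m^4\le C$, the first norm is $(1+o_P(1))\sqrt{n\bar\ell}$. The right side thus vanishes with probability tending to one, and $P(\Lambda\ge1)\to0$.

\textbf{Step 4: Return to stumps.} For fixed $\gamma>0$, let $\Theta\subset\cC$ be a $\gamma$-net for $\|\cdot\|$ that contains $0$ and has $\log|\Theta|=O(n)$. Take $\psi(t)=(1-t)_+^2$ and $m_\theta=m$ for all $\theta$.

With probability tending to one, the map $g\mapsto(G_i(g))_i$ has norm at most $C\sqrt n$ on the span of $\cC$. On the intersection with $\{\Lambda<1\}$ we have $\min_\Theta L^G\le C\gamma^2+o(1)$. Always $\min_\Theta L^G\le L^G(0)$, which has bounded second moment. So $E\min_\Theta L^G\le C\gamma^2+o(1)$.

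Proposition \ref{prop:univ}(b) gives the same bound for $E\min_\Theta L$. As $\gamma$ is arbitrary, there is a data-dependent $g\in\cC$ whose violations $z_i=(1-y_i[m+g](x_i))_+$ satisfy $|z|=o_P(\sqrt n)$.

Lemma \ref{lem:interp} supplies $f_1$ with $f_1(x_i)=y_iz_i$ and $\|f_1\|_\cH=o_P(n/\sqrt p)$. The function $m+g+f_1$ is feasible and has norm at most $V/2+o_P(n/\sqrt p)$. Letting $\delta\to0$ in the definition of $V$ completes the proof.
\end{proof}

\subsection{Proofs of the theorems and corollaries}

\begin{proof}[Proof of Theorem \ref{thm:margin}]
We have $2b=4\pi/\sqrt6$, so Proposition \ref{prop:upper} gives the lower bound on $\rho_n$. For the upper bound, fix $\eta>0$ and apply Proposition \ref{prop:lower} with $v_n=J_*/(b(1+\eta))$ and $\delta\le\kappa/8$. A feasible $f$ with $\|f\|_\cH\le v_nn/(2\sqrt p)$ would yield $(m,r)$ with
\[
J_*r\le\ell(m,r)\le\frac{J_*r}{1+\eta}+\delta .
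\]
By \eqref{eq:coerc}, $r\ge\kappa/16$. Since $J_*\ge\kappa/2$, the display is impossible when $\delta$ is small in terms of $\eta$ and $\kappa$. Now use \eqref{eq:rho}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:err}]
Fix $0<\delta\le\kappa/8$. Divide an ensemble with margin at least $(1-\delta_n)\rho_n$ by its margin. This does not change its test error. By Proposition \ref{prop:upper}, with probability tending to one every such function is covered by Proposition \ref{prop:lower} with $v_n=(1+\delta)J_*/(b(1-\delta_n))$. We obtain $(m,r)$ with
\[
|\err(f)-\err(m,r)|\le\delta,\qquad\ell(m,r)\le\frac{1+\delta}{1-\delta_n}J_*r+\delta\le12r+\delta .
\]
By \eqref{eq:coerc}, $c\le r\le C$ and $\|m\|\le C$, with constants depending only on $\kappa$. The same bounds hold for $(m_*,r_*)$.

By \eqref{eq:gap}, $\|m-m_*\|^2+(r-r_*)^2\le C(\delta_n+\delta)$. The map $(m,r)\mapsto\err(m,r)$ is Lipschitz on the region just described. Since $\delta$ is arbitrary, (i) follows.

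For (ii), take $\delta_n=2/3$ and put $\chi(x)=|E(Y\mid X=x)|$. Then $0\le\chi\le1$ and $E\chi=1-2\err_B\ge2a$. Conditioning on $X$ shows that
\[
\err(m,r)-\err_B\ge E\big[\chi(X)\,\Phi(-|m(X)|/r)\big].
\]
Choose $u=u(\kappa,a)$ with $P(|m(X)|>u)\le a$. The right side is at least $a\Phi(-u/c)$. Now take $\delta$ smaller than half of this number.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ada}]
We recall the margin estimate for AdaBoost; see also \cite{Tel13}. We may assume $0<\rho_n<1$. Averaging the constraints of a maximum margin ensemble against $D_t$ gives $\gamma_t\ge\rho_n$, and $\gamma_t<1$ because no stump is perfect.

With $a_t=\tanh^{-1}\gamma_t$, round $t$ multiplies the exponential loss by $\cosh(a_t-\alpha_t)/\cosh a_t$. By concavity of $\tanh$, the negative logarithm of this factor is
\[
\int_{(1-\nu)a_t}^{a_t}\tanh s\,ds\ge(1-\nu/2)\gamma_t\alpha_t .
\]
Thus $\min_iy_iF_t(x_i)\ge(1-\nu/2)\rho_n\sum_{s\le t}\alpha_s-\log n$. Also $\sum_{s\le t}\alpha_s\ge\nu\rho_nt$. The normalized ensemble therefore has margin at least
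\begin{equation}\label{eq:adam}
\rho_n\Big(1-\frac\nu2-\frac{\log n}{\nu t\rho_n^2}\Big).
\end{equation}
Lemma \ref{lem:interp} with $z=(y_i)_i$ gives $\rho_n\ge c\sqrt p/n$. The last term in \eqref{eq:adam} is then $o(1)$ for $t\ge t_n$, and Theorem \ref{thm:err} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fixed}]
Suppose that the statement fails. Then there are $p_k\to\infty$ and densities $q_k$ for which it fails at infinitely many $n$. For a fixed density, the averages over the $M$-grid converge in $L^1$ as $M\to\infty$. So we can choose one of these sample sizes, $n_k\ge kp_k$, such that $M=\lfloor\sqrt{n_k/p_k}\rfloor$ gives $E_0|q_k-q_k^\circ|\le1/k$. This sequence satisfies Assumptions \ref{a1}--\ref{a3} and contradicts Theorem \ref{thm:err}. The statement about AdaBoost follows from (ii), \eqref{eq:adam} and Lemma \ref{lem:interp}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flip}]
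For each $r$, the pointwise minimizer of $\ell(\cdot,r)$ is a constant multiple of $\sigma(x_1)$, and this function is additive. Write $m=\mu\sigma(x_1)$, $s=(\mu-1)/r$ and $t=(\mu+1)/r$. Put $K(u)=E(u-Z)_+^2=uH(u)+\Phi(u)$, so that $K'=2H$. Then
\[
\frac{\ell(m,r)}r=\frac{2D}{t-s},\qquad D=(1-\varepsilon)K(-s)+\varepsilon K(t).
\]
The stationarity equations are $2(1-\varepsilon)H(-s)=2\varepsilon H(t)=D/(t-s)$. Substituting the formula for $K$ shows that they are equivalent to \eqref{eq:st}.

A stationary point of $\ell/r$ with value $J$ is a stationary zero of the convex function $\ell-Jr$. It is therefore the unique minimizer. Since $\mu/r=(s+t)/2$, we get $\err_*=\mathcal R(\varepsilon)$, and Theorem \ref{thm:err} gives the convergence.

Let $\varepsilon\to0$. The first equation in \eqref{eq:st} and $s<t$ force $t\to\infty$. The ratio $\Phi(u)/H(u)$ tends to $0$ as $u\to\infty$ and is asymptotic to $|u|$ as $u\to-\infty$. The second equation therefore gives $s\to\infty$ and $t=(2+o(1))s$. The first then gives $\log(1/\varepsilon)=(1+o(1))s^2/2$. Hence
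\[
\log\Phi\big(-(s+t)/2\big)=-(9/8+o(1))s^2=(9/4+o(1))\log\varepsilon .\qedhere
\]
\end{proof}

\section{Discussion}\label{sec:disc}
We have determined the margin and the test error of maximum margin boosting with stumps when $1\ll p\ll n$. The result has three limitations.

First, for AdaBoost without shrinkage we prove that the error stays away from the Bayes error, but we do not identify its limit. That algorithm need not maximize the margin, so its limit may differ from $\err_*$.

Second, the Gaussian noise in our formula arises from summing over many features. For a small fixed $p$ the limit should depend on $p$, and our method does not compute it. When $p$ is comparable to $n$, the long-interval asymptotics of Lemma \ref{lem:bm} no longer apply.

Third, deeper trees do not give additive scores, so the independence between blocks is lost. The ratio $\ell/r$ arose because the squared Gaussian width is linear in the radius. It would be interesting to know whether trees of any fixed depth lead to the same ratio, minimized over a larger class of scores.

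\appendix
\section{Proof of the Lemmas}

\subsection{The variational problem}
\begin{proof}[Proof of Lemma \ref{lem:pop}]
For each $x$ there is a label $y$ with $ym(x)\le0$, and its weight $q(x,y)/2$ is at least $\kappa/2$. For this label and $Z<0$, the loss is at least $1+m(x)^2+r^2Z^2$. This proves \eqref{eq:coerc}, and hence $J_*\ge\kappa/2$. Also $J_*\le\ell(0,1)\le2$.

The same label bounds the Hessian of the function $(a,r)\mapsto\sum_y\frac12q(x,y)E(1-ya-rZ)_+^2$ for $r>0$. In the direction $(u,w)$, the Hessian is at least
\[
\kappa E\big[(yu+wZ)^2;\,Z<0\big]\ge\kappa\Big(\frac12-\frac1{\sqrt{2\pi}}\Big)(u^2+w^2)\ge\frac\kappa{10}(u^2+w^2).
\]
Thus $\ell(m,r)-J_*r$ is continuous and strongly convex on $\cA\times[0,\infty)$. It is nonnegative, and its infimum is zero because \eqref{eq:coerc} bounds $r$ along a minimizing sequence for $\ell/r$. It therefore has a unique zero $(m_*,r_*)$, and \eqref{eq:gap} holds. Finally, $r_*>0$ by \eqref{eq:coerc}.
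\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:trunc}]
Restricting to $Ym(X)\le0$ and $Z\le-1$, and using $\Phi(-1)>1/7$, we get
\[
\ell_R(m,r)\ge\frac\kappa{14}\max\big\{(1+r)^2,\ E_0\min(m^2,R^2)\big\}.
\]
The hypothesis now gives $r\le C$ and $E_0\min(m^2,R^2)\le C$.

Under $P_0$ the variables $m_j(X_j)$ are independent. Let $\phi_j$ be their characteristic functions and $\phi=\prod_j\phi_j$. For $0\le t\le1/R$ we have $1-\mathrm{Re}\,\phi(t)\le C/R^2$. For large $R$, it follows that
\[
\sum_j\big(1-|\phi_j(t)|^2\big)\le-\log|\phi(t)|^2\le C/R^2 .
\]
Average over $t\in[0,1/R]$ and use $1-\frac{\sin u}u\ge\frac17\min(u^2,1)$. With $X'$ an independent copy of $X$ under $P_0$, this gives
\[
\sum_jE_0\min\big\{(m_j(X_j)-m_j(X_j'))^2,R^2\big\}\le C .
\]
Fixing a suitable value of $X'$, we can write $m=a+\sum_j\xi_j(X_j)$ with a constant $a$ and $\sum_jE_0\min(\xi_j^2,R^2)\le C$.

Put $m'=a+\sum_j\xi_j1\{\xi_j^2\le R\}$. Then $\sum_jP_0(\xi_j^2>R)\le C/R$, which bounds $P(m'\ne m)$. The $P_0$-variance of $m'$ is at most $C$. For large $R$ we also have $P_0(|m'|\le C)\ge1/2$, so Chebyshev's inequality gives $|E_0m'|\le C$. The summands of $m'$ are independent and bounded by $\sqrt R$, so $E_0m'^4\le CR$.

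Let $Q=3(1+m'^2+r^2Z^2)$, which dominates the loss of $(m',r)$. Then
\[
\ell(m',r)-\ell_R(m,r)\le\frac1\kappa\sum_jE_0\big[Q\,1\{\xi_j^2>R\}\big]+\frac{E_0Q^2}{\kappa R^2}.
\]
On the event $\{\xi_j^2>R\}$, the function $m'$ equals the sum with its $j$th term omitted. That sum is independent of $X_j$ and has bounded second moment. Both terms on the right are therefore at most $C/R$.
\end{proof}

\subsection{Brownian estimates}
\begin{proof}[Proof of Lemma \ref{lem:bm}]
Fix a grid $0=t_0<\dots<t_k=T$. For $h$ constant between grid points, summation by parts gives
\[
\int h\,dB-\TV(h)=\min_\phi\int h\phi' .
\]
The minimum is over piecewise linear $\phi$ on this grid with $\phi(0)=0$, $\phi(T)=B(T)$ and $|\phi(t_i)-B(t_i)|\le1$. By the minimax theorem, the supremum of $Q_T$ over such $h$ is $\frac12\min_\phi\int\phi'^2$. Refining the grid and using weak compactness in $L^2$, we obtain
\[
2\sup_hQ_T(h)=\mathcal E_T:=\min\Big\{\int_0^T\phi'^2:\ \phi(0)=0,\ \phi(T)=B(T),\ \|\phi-B\|_\infty\le1\Big\}.
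\]
This is the energy of the taut string in a tube of radius one. Lifshits and Setterqvist \cite{LS15} proved that $\mathcal E_T/T$ converges in $L^1$ to a positive constant as $T\to\infty$. Lifshits and Podchishchailov \cite{LP24} identified the constant as $\pi^2/24$. Hence $e(T)/T\to c_0$.

By Brownian scaling,
\begin{equation}\label{eq:scale}
E\sup_g\Big\{\int_Ig\,dB-\frac12\int_Ig^2-\tau\TV(g)\Big\}=e\big(|I|/\tau^2\big)
\end{equation}
for every interval $I$ and every $\tau>0$. In particular $e$ is nondecreasing. Part (i) follows.

For (ii), let $T$ be large. The supremum of $Q_T$ may be taken over countably many step functions. By monotone convergence, there is a function $h$ of $B$ with finite range such that $EQ_T(h)\ge e(T)-1$. Since $Q_T(h/2)=\frac12Q_T(h)+\frac18\int h^2$, we get $E\int h^2\le4e(T)+4\le CT$.

We can therefore choose deterministic points $a\in(0,\sqrt T)$ and $a'\in(T-\sqrt T,T)$, at which all possible values of $h$ are continuous, with $Eh(a)^2+Eh(a')^2\le C\sqrt T$. Put $h_1=h1_{[a,a')}$. The two removed intervals together contribute at most $2e(\sqrt T)\le C\sqrt T$ to $EQ_T(h)$. The two new jumps have expected size $O(T^{1/4})$. Thus
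\[
E\Big[\int h_1\,dB-\frac12\int h_1^2-\TV^\circ(h_1)\Big]\ge e(T)-C\sqrt T .
\]
Finally, subtract from $h_1$ its mean $\bar h$ on $[0,T)$. The expression in brackets changes by
\[
-\bar hB(T)+\tfrac12T\bar h^2-2|\bar h|\ge-\frac{B(T)^2}{2T}-2|\bar h|,
\]
which has expectation at least $-C$. Taking $T$ large proves (ii).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:width}]
Fix $s>0$ and put $\tau=s\sqrt{p/n}$. Let $D$ be the supremum of $W(g)-\tau\TV_\cP(g)$ over $\cP$-centered $g$ with $\|g\|\le1$. By homogeneity,
\[
\tfrac12D^2=\sup_g\big\{W(g)-\tfrac12\|g\|^2-\tau\TV_\cP(g)\big\},
\]
where $g$ now ranges over all $\cP$-centered functions. After dropping the centering constraints, this supremum splits over the intervals of $\cP$. By \eqref{eq:scale} and Lemma \ref{lem:bm}(i), for every small $\eta>0$,
\[
\tfrac12ED^2\le\sum_j\sum_{I\in\cP_j}e\big(|I|/\tau^2\big)\le(c_0+\eta)\,n/s^2+C_\eta|\cP| .
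\]
Gaussian concentration gives $D\le ED+O_P(1)$, so $D\le\sqrt n(\sqrt{2c_0}/s+o_P(1))$. For every $g$ in the statement, with $r=\|g\|$, we deduce
\[
W(g)\le rD+\tau\TV_\cP(g)\le\sqrt n\big(r\sqrt{2c_0}/s+sv_n+r\,o_P(1)\big).
\]
The infimum of $r\sqrt{2c_0}/s+sv$ over $s>0$ is $\sqrt{bvr}$. For bounded $v$, the pair $(r,v)/(1+r)$ lies in a compact set. By Dini's theorem, a fixed finite set of values of $s$ attains this infimum to within $\eta(1+r)$ for all such $(r,v)$. Use the last display for these finitely many $s$, square, and take $\eta$ small.
\end{proof}

\subsection{Exact interpolation}
\begin{proof}[Proof of Lemma \ref{lem:interp}]
By duality for the convex hull of the vectors $(h(x_i))_i$, $h\in\cH$, it suffices to show that, with probability at least $1-e^{-n}$,
\begin{equation}\label{eq:dual}
\sup_{h\in\cH}\Big|\sum_iu_ih(x_i)\Big|\le1\quad\Longrightarrow\quad|u|^2\le Cn/p .
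\end{equation}
For such $u$, the sum of $u_i$ over the samples in any interval of any axis has absolute value at most $1$. Almost surely there are no ties, so $\|u\|_\infty\le1$.

Let $K\ge1$ be a constant to be chosen and put $N=\lceil Kn/p\rceil$. For each interval $I$ of the $N$-grid, let $\chi_I$ equal $1$ on its left half, $-1$ on its right half and $0$ elsewhere. Define the seminorm
\[
S(w)=\sum_j\sum_I\Big|\sum_iw_i\chi_I(x_{ij})\Big| .
\]
Then $S(u)\le2pN$. Suppose that $|u|\ge9\sqrt N$, and scale $u$ down so that equality holds.

Round the coordinates of $u$ independently and without bias to neighboring points of $p^{-1/2}\mathbb Z$, obtaining $w$. Then $\|w\|_\infty\le2$ and $|w-u|^2\le n/p\le N$. If $n_{jI}$ is the number of samples with $x_{ij}\in I$, the expectation over the rounding satisfies
\[
ES(w-u)\le\sum_j\sum_I\sqrt{n_{jI}/p}\le pN\sqrt{n/(Np)}\le pN .
\]
So there is $w\in p^{-1/2}\mathbb Z^n$ with
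\begin{equation}\label{eq:lat}
\|w\|_\infty\le2,\qquad8\sqrt N\le|w|\le10\sqrt N,\qquad S(w)\le3pN .
\end{equation}
Since $pN\le2Kn$, at most $(C\sqrt K)^n$ lattice vectors satisfy the first two conditions.

Fix one of them, and let the samples have law $P_0$. Each sum $\sum_iw_i\chi_I(x_{ij})$ has independent symmetric terms and variance $\sigma^2=|w|^2/N\ge64$. Its fourth moment is at most $3\sigma^4+4\sigma^2\le4\sigma^4$. By H\"older's inequality its mean absolute value is at least $\sigma/2\ge4$. Thus $E_0S(w)\ge4pN$.

Changing $x_{ij}$ changes $S(w)$ by at most $2|w_i|$, and $\sum_{i,j}4w_i^2\le400pN$. The bounded differences inequality gives
\[
P_0^{\otimes n}\big(S(w)\le3pN\big)\le e^{-pN/200}\le e^{-Kn/200}.
\]
The law of the sample is at most $\kappa^{-n}P_0^{\otimes n}$. The probability that some $w$ satisfies \eqref{eq:lat} is therefore at most $(C\sqrt Ke^{-K/200}/\kappa)^n$, which is below $e^{-n}$ for a suitable $K=K(\kappa)$. Outside this event, $|u|^2<81N\le162Kn/p$. This proves \eqref{eq:dual}.
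\end{proof}

\end{document}
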